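\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.16in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{informalA}{Informal version of Theorem \ref{thm: decorated}}
\newtheorem*{informalB}{Informal version of Theorem \ref{thm: minimal}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tot}{\mathbb{E}}
\newcommand{\phy}{\mathbb{E}_{\vee}}
\newcommand{\intl}{\mathbb{E}_{<}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sK}{\mathscr{K}}
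\newcommand{\sV}{\mathscr{V}}
\newcommand{\rk}{\mathrm{rk}}

\title{Cut and project sets with polytopal window: local rules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which polytopal cut and project sets can be forced by local rules after a decoration of polytopal cut and project type. This is possible if and only if the data are algebraic and every facet of the window satisfies one inequality between the two numbers that govern the complexity function. For sets of minimal complexity we also solve the problem without decorations: perfect local rules exist if and only if the arrangement of singular hyperplanes is rigid, which is a finite condition of linear algebra. Both results hold in every dimension and codimension, and neither assumes that competing patterns are planar. Finally, we give cut and project sets in the plane which have perfect local rules and complexity of arbitrarily high degree.
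\end{abstract}
\maketitle

\section*{Introduction}

The atoms of a solid interact over short distances, yet in a quasicrystal they sustain a non-periodic order over macroscopic ones. The Penrose tilings show how this can happen. They are defined by a finite list of allowed patches, and de Bruijn \cite{dB81} proved that they are obtained by projecting a slice of a higher dimensional lattice. It has been a basic problem of Aperiodic Order, at least since the work of Levitov \cite{Lev88}, to decide which cut and project sets share this property.

We study the problem for convex polytopal windows. Thus $\Gamma$ is a lattice in a $k$-dimensional space $\tot=\phy\oplus\intl$, the window $W$ is a polytope in $\intl$, and $\Lambda$ is the projection to the $d$-dimensional space $\phy$ of the lattice points in a translate of $W+\phy$. A point set is $R$-legal if all of its patches of radius $R$ occur in $\Lambda$. One says that $\Lambda$ has \emph{perfect local rules} if, for some $R$, every $R$-legal set is locally indistinguishable from $\Lambda$. It has \emph{strong local rules} if every $R$-legal set is a cut and project set for the same data, with no condition on lattice points in the boundary of the strip. Often rules exist only after the points are coloured. The classical colourings, such as those given by Ammann bars, come from subdividing the window into smaller polytopes. We also allow a torus to be added to the internal space, and call the result a \emph{polytopal decoration}. The decorated pattern is then still a polytopal model set.

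Most earlier work concerns canonical windows. Levitov \cite{Lev88} found a necessary condition for strong rules without decoration, and Le \cite{Le97} showed that the slope must be algebraic. B\'edaride and Fernique \cite{BF20} characterised the slopes determined by finitely many patches, among tilings already known to be canonical projection tilings. Decorations for quadratic slopes were constructed by Le, Piunikhin and Sadov \cite{LPS92,LP95}; see also Katz \cite{Kat95}. The recent tile sets of \cite{KLM26,AHI26} are quadratic as well. Olami \cite{Ola91} constructed special windows with strong rules for rotationally symmetric and icosahedral lattices. Colours which record a hierarchy or a computation lead to a different theory. They can force substitution tilings \cite{GS98}, and any computable slope up to bounded fluctuations \cite{FS19}.

Our starting point is the calculation by Koivusalo and Walton \cite{KW21}, extending Julien \cite{Jul10}, of the number $p(r)$ of patches of radius $r$. Its growth is determined by two integers attached to each hyperplane $H$ bounding the window. These are the rank $\rk(H)$ of the stabiliser of $H$ in $\Gamma$, and the dimension $\beta_H$ of the span of its projection to $\intl$. The same integers decide the existence of local rules.

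\begin{informalA}
A polytopal cut and project set has a polytopal decoration with strong local rules if and only if its lattice and window are algebraic and $\rk(H)>\beta_H$ for every $H$. When $d=2$, the second condition says that $p(r)\asymp r^{k-2}$.
\end{informalA}

The two conditions extend the obstructions of Le and Levitov. The substance of the theorem is that there are no others, whatever the algebraic degree or the shape of the polytope.

Our second result allows no decoration. It applies to aperiodic sets of minimal complexity $p(r)\asymp r^d$, and so to all aperiodic linearly repetitive ones. We call the translates of the hyperplanes $H$ by the projected lattice the \emph{cuts}.

\begin{informalB}
An aperiodic polytopal cut and project set of minimal complexity has perfect local rules if and only if it has strong local rules, if and only if its arrangement of cuts is rigid. Rigidity can be tested by solving two finite systems of linear equations.
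\end{informalB}

We do not classify undecorated sets of higher complexity. Theorem \ref{thm: examples} shows that this class is not empty: already in the plane, perfect local rules are compatible with $p(r)\asymp r^N$ for every $N\geq3$.

All three results rest on Proposition \ref{prop: forcing}. A legal set has a local internal parameter, which may drift slowly from place to place. It nevertheless selects one side of each cut. Where three or more dependent cuts meet, these choices obey an additive constraint, which first straightens the drift and then removes it. The use of three families of lines to obtain planarity goes back to \cite{Lev88}; see also \cite{BF15}, and the Sturmian lattices of \cite{AHI26}. To reach an arbitrary algebraic facet, we write its equation as a sum of equations of Sturmian cuts and compare the two along a line in physical space.

\subsection*{Outline of the paper}
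Section \ref{sec: schemes} defines decorations and local rules. Section \ref{sec: cuts} describes the arrangement of cuts and its deformations, and Section \ref{sec: forcing} gives a criterion for local rules to force a family of cuts. We treat minimal complexity in Section \ref{sec: minimal} and decorations in Section \ref{sec: decorations}. The examples of high complexity are in Section \ref{sec: examples}.

\subsection*{Summary of notation}
\begin{itemize}
\item $y_\vee$, $y_<$ : the components of $y\in\tot$ in $\phy$ and $\intl$; $n=k-d=\dim\intl$.
\item $V(H)$ : the linear subspace parallel to a hyperplane $H$.
\item $\Gamma^H$, $D_H$ : the stabiliser and the worm space of $H$.
\item $Y(\theta)$ : the lattice points selected by the parameter $\theta\in\intl$.
\item $G_\ell$, $L_\ell$, $P_\ell$ : the rational span of the values of a form $\ell$ on $\Gamma$, and two associated linear maps.
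\item $f\ll g$, $f\asymp g$ : $f=O(g)$, respectively $f\ll g\ll f$.
\end{itemize}

\section{Cut and project schemes, decorations and local rules}\label{sec: schemes}

A {\bf scheme} consists of a $k$-dimensional Euclidean space $\tot=\phy\oplus\intl$, with summands of dimensions $d,n>0$, and a lattice $\Gamma\leqslant\tot$ for which $\Gamma_<$ is dense in $\intl$. Density means that no proper rational subspace contains $\phy$, or equivalently that $\phy$ acts minimally on $\tot/\Gamma$. The two projections are $\pi_\vee$ and $\pi_<$.

A {\bf window} is a compact convex polytope in $\intl$ with non-empty interior. Let $(W_j)$ be a finite family of windows. A {\bf cut} is a hyperplane $H+\gamma_<$, where $\gamma\in\Gamma$ and $H$ is the hyperplane of a facet of a window. A point $\theta\in\intl$ is {\bf generic} if it lies on no cut. We put $Y(\theta)=(Y_j(\theta))$, where
\[
Y_j(\theta)=\{\gamma\in\Gamma\mid\theta+\gamma_<\in W_j\}.
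\]

Suppose that there is one window $W$ and that $\pi_\vee$ is injective on $\Gamma$. For generic $\theta$ we call $\Lambda=Y(\theta)_\vee$ a {\bf polytopal cut and project set}. By density, its finite patches do not depend on $\theta$ up to translation. It is aperiodic precisely when $\pi_<$ is injective on $\Gamma$. We call $\Lambda$ {\bf algebraic} if, in some basis of $\intl$ and after translating $W$, the points of $\Gamma_<$ and the vertices of $W$ have algebraic coordinates.

\begin{definition}
A {\bf polytopal decoration} of $\Lambda$ consists of the following, for some $m\geq0$.
\begin{enumerate}
\item A scheme with total space $\tot'=\tot\times\R^m$, physical space $\phy$ and internal space $\intl'=\intl\times\R^m$. Its lattice $\Gamma'$ projects onto $\Gamma$ and meets $\R^m$ in $\Z^m$.
\item Finitely many windows in $\intl'$, called {\bf cells}, whose $\Z^m$-translates tile $W\times\R^m$. Each cell is given a colour.
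\end{enumerate}
\end{definition}

Fix $\theta'\in\intl'$. Each $\gamma\in\Gamma$ determines a point $\theta'+\gamma'_<$ of $\intl\times(\R^m/\Z^m)$, where $\gamma'\in\Gamma'$ is any lift. We call $\gamma$ {\bf singular} if this point is on the boundary of a cell. A non-singular $\gamma$ contributes $\gamma_\vee$, with the colour of the cell containing this point, or nothing if there is no such cell. A generic $\theta'$ gives a coloured version $\Lambda'$ of $\Lambda$. The undecorated set is the case of $m=0$ and one cell.

\begin{definition}
A coloured subset of $\phy$ is {\bf $R$-legal} if its restriction to each closed ball of radius $R$ is a translate of the restriction of $\Lambda'$ to such a ball. We say that $\Lambda'$ has
\begin{enumerate}
\item {\bf strong local rules} if, for some $R$, every $R$-legal set has a translate in $\Gamma_\vee$ which agrees with the coloured set of some $\theta'$ at all non-singular $\gamma$;
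\item {\bf perfect local rules} if, for some $R$, every $R$-legal set is $R'$-legal for all $R'$.
\end{enumerate}
\end{definition}

It is easier to work in the lattice, and with windows that may overlap.

\begin{definition}
A family $Y=(Y_j)$ of subsets of $\Gamma$ is {\bf $R$-admissible} if for each $x\in\phy$ there is a generic $\theta(x)$, called a {\bf phase} at $x$, such that $Y$ and $Y(\theta(x))$ agree on $\{\gamma\mid\|\gamma_\vee-x\|\leq R\}$. We call $Y_j$ {\bf exact} at $\theta$ if
\[
\theta+\gamma_<\in\mathring W_j\ \Longrightarrow\ \gamma\in Y_j\ \Longrightarrow\ \theta+\gamma_<\in W_j .
\]
\end{definition}

An $R$-admissible family for the cells of a decoration projects to an $R$-legal set. Without decoration there is a converse.

\begin{lemma}\label{lem: lift}
For large $R$, the $R$-legal sets for $\Lambda$ are the translates of the sets $Y_\vee$ with $Y$ being $R$-admissible. Hence $\Lambda$ has strong local rules if and only if, for some $R$, each $R$-admissible $Y$ is exact at some point. Perfect local rules for $\Lambda$ are strong.
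\end{lemma}

\begin{proof}
Translate a legal set $X$ so that it contains $0$. Any two of its points are joined by a chain with short steps, and these steps lie in $\Gamma_\vee$. So $X=Y_\vee$ for some $Y\subseteq\Gamma$. On each $R$-ball, $X$ is non-empty and agrees with a translate of $\Lambda$, necessarily by an element of $\Gamma_\vee$. Thus $Y$ is $R$-admissible. If it is $R'$-admissible for all $R'$, the corresponding phases at $0$ are bounded, and $Y$ is exact at any limit point of them.
\end{proof}

\section{Worms, concurrences and redrawings}\label{sec: cuts}

A {\bf form} is a non-zero linear functional on $\tot$ which vanishes on $\phy$. Every hyperplane of $\intl$ can be written $H=\{\ell=b\}$ with $\ell$ a form. Its {\bf stabiliser} is $\Gamma^H=\Gamma\cap\ker\ell$. As in \cite{KW21}, $\rk(H)$ is the rank of $\Gamma^H$ and $\beta_H$ is the dimension of the real span of $\Gamma^H_<$. The {\bf worm space} of $H$ is
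\[
D_H=D_\ell=\phy\cap\langle\Gamma^H\rangle_\R,\qquad\text{so that}\qquad\dim D_H=\rk(H)-\beta_H<d .
\]
When the parameter crosses a cut parallel to $H$, the points that change lie near a translate of $D_H$. For the Penrose tilings these are the Conway worms. A {\bf flag} is a set of $n$ facet hyperplanes whose forms are independent.

\begin{theorem}[{\cite[Theorem 6.1]{KW21}}]\label{thm: KW}
A polytopal cut and project set has $p(r)\asymp r^\alpha$, where $\alpha$ is the maximum over flags $f$ of $\sum_{H\in f}(d-\rk(H)+\beta_H)$.
\end{theorem}

For a non-zero finite-dimensional $\Q$-subspace $G\subseteq\R$, put $\widehat G=G\otimes_\Q\R$. Let $t\colon\widehat G\to\R$ be multiplication, and let $\widehat G_0=\ker t$. A real number $a\neq0$ induces an isomorphism $a\otimes1\colon\widehat G\to\widehat{aG}$.

\begin{lemma}\label{lem: projections}
One may choose linear projections $P_G\colon\widehat G\to\widehat G_0$ which are intertwined by all of the maps $a\otimes1$.
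\end{lemma}

\begin{proof}
It is enough to treat one $G$ in each scaling class, and to make $P_G$ commute with the number field $F_G=\{a\in\R\mid aG\subseteq G\}$. The algebra $F_G\otimes\R$ is semisimple, so the submodule $\widehat G_0$ has an invariant complement.
\end{proof}

For a form $\ell$, let $G_\ell$ be the $\Q$-span of the dense subgroup $\ell(\Gamma)\subseteq\R$. Let $L_\ell\colon\tot\to\widehat{G_\ell}$ be the linear map with $L_\ell(\gamma)=\ell(\gamma)\otimes1$ for $\gamma\in\Gamma$, and put $P_\ell=P_{G_\ell}L_\ell$. Then $\ell=tL_\ell$, the kernel of $L_\ell$ is the span of the stabiliser, and $L_\ell(\Gamma)$ is a lattice. One should think of $P_\ell(\gamma)$ as the position, transverse to $D_H$, of the worm of $H-\gamma_<$.

\begin{definition}
A {\bf circuit} is a list of $q\geq3$ forms with $\ell_1+\dots+\ell_q=0$, any $q-1$ of which are independent. It is {\bf additive} if the spaces $G_{\ell_i}$ are all equal to one space $G$, and $(L_{\ell_1},\dots,L_{\ell_{q-1}})$ maps $\tot$ onto $\widehat G^{q-1}$ and $\phy$ onto $\widehat G_0^{q-1}$.

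A {\bf concurrence} is a list of cuts $C_i=\{\ell_i=b_i\}$ whose forms are a circuit and which have a common point, that is, $\sum b_i=0$. It is {\bf additive} if its circuit is.
\end{definition}

Concurrences are a version of the coincidences of \cite{BF20}. For an additive concurrence there is a finitely generated subgroup $S$ spanning $G$, and so dense in $\R$, such that
\begin{equation}\label{eq: slide}
g_i\in S,\ \textstyle\sum g_i=0\quad\Longrightarrow\quad(\{\ell_i=b_i+g_i\})_i\text{ is a $\Gamma_<$-translate of }(C_i)_i .
\end{equation}
We may take $S$ to depend only on the circuit.

\begin{definition}
Let $\sC$ be a $\Gamma$-invariant set of cuts, and $\sK$ a $\Gamma$-invariant set of concurrences among them.
\begin{enumerate}
\item A {\bf strain} of $\sC$ is a linear map $T\colon\phy\to\intl$ with $T(D_C)\subseteq V(C)$ for all $C\in\sC$.
\item A {\bf $\sK$-redrawing} assigns to each $C\in\sC$ a vector $u(C)\in\intl/V(C)$, in such a way that $\sum\ell_i(u(C_i))=0$ for every concurrence in $\sK$. It is {\bf periodic} if it is constant on the orbits of some finite index subgroup of $\Gamma$. It is a {\bf translation} if one vector represents every $u(C)$.
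\end{enumerate}
When $\sK$ contains all concurrences we speak simply of redrawings. The arrangement of all cuts is {\bf rigid} if its only strain is $0$ and its only periodic redrawings are translations.
\end{definition}

So a redrawing moves each cut parallel to itself without destroying any concurrence, as for parallel redrawings in rigidity theory. A strain is an infinitesimal tilt of $\phy$ which preserves the worms.

We need two elementary facts. The first is the transposition theorem for strict inequalities \cite[Section 7.8]{Sch86}, applied to a minimal inconsistent subsystem.

\begin{lemma}\label{lem: Motzkin}
If finitely many open half-spaces have no common point, then some of them can be written as $\{\ell_i<b_i\}$, $1\leq i\leq q$, where $\sum\ell_i=0$, $\sum b_i\leq0$, and any $q-1$ of the $\ell_i$ are independent.
\end{lemma}

\begin{lemma}\label{lem: threshold}
Let $S$ be a dense subgroup of $\R$ and let $q\geq3$. For $1\leq i\leq q$ let $S=A_i\sqcup B_i$, with $A_i$ bounded below and $B_i$ bounded above. If $0\notin A_1+\dots+A_q$ and $0\notin B_1+\dots+B_q$, then $\inf A_i=\sup B_i$ for every $i$.
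\end{lemma}

\begin{proof}
Density gives $\inf A_i\leq\sup B_i$. Take $a\in A_3+\dots+A_q$ and $b\in B_3+\dots+B_q$. If $g\in A_1$ then $-g-a\in B_2$, and therefore $g+a-b\in A_1$. Since $A_1$ is non-empty and bounded below, $a\geq b$. Hence $\sum_{i\geq3}\inf A_i\geq\sum_{i\geq3}\sup B_i$. This proves the claim for $i\geq3$, and the rest follows by symmetry.
\end{proof}

\section{Forcing a family of cuts}\label{sec: forcing}

Fix a scheme and a finite family of windows. We do not require $\pi_\vee$ to be injective on $\Gamma$. Call a facet with hyperplane $H$ {\bf large} if the $\Gamma^H_<$-translates of its relative interior cover $H$. A cut is {\bf readable} if it is a $\Gamma_<$-translate of the hyperplane of a large facet. This is a form of the quasicanonical condition of \cite{KW21}, imposed on one cut at a time.

\begin{proposition}\label{prop: forcing}
Let $\sC$ be a $\Gamma$-invariant set of readable cuts, and let $\sK$ be a union of finitely many orbits of concurrences among them. Suppose that
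\begin{enumerate}
\item every cut in $\sC$ belongs to an additive concurrence in $\sK$;
\item the only strain of $\sC$ is $0$;
\item every periodic $\sK$-redrawing is a translation.
\end{enumerate}
Then there is $c>0$ with the following property. Let $\sC_0\subseteq\sC$ be finite, let $\rho>0$, and let $R$ be sufficiently large. For each $R$-admissible $Y$, with phases $\theta(x)$, there are a point $\theta_\infty$ and an open side $s(C)$ of each $C\in\sC$ such that
\begin{itemize}
\item[(a)] $\|\theta(x)-\theta_\infty\|\leq c$ for all $x$;
\item[(b)] $\theta_\infty$ lies in the closure of every $s(C)$;
\item[(c)] $\theta(x)\in s(C-\gamma_<)$ whenever $C\in\sC_0$, $\|\gamma_\vee-x\|\leq\rho$ and $\|\theta_\infty+\gamma_<\|\leq\rho$;
\item[(d)] the sides $s(C_i)$ of each additive concurrence in $\sK$ have a common point.
\end{itemize}
\end{proposition}

By (b) and (c), a strict inequality satisfied by $\theta_\infty$ with respect to a cut as in (c) is also satisfied by $\theta(x)$.

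\begin{corollary}\label{cor: forcing}
Under the same hypotheses, the following hold for large $R$.
\begin{enumerate}
\item If all facets of $W_j$ lie in cuts of $\sC$, then $Y_j$ is exact at $\theta_\infty$.
\item If this applies to every window, and the sides $s(C)$ of the cuts through $\theta_\infty$ have a common point, then $Y$ is $R'$-admissible for all $R'$.
\end{enumerate}
\end{corollary}

\begin{proof}
By (a), only those $\gamma$ with $\theta_\infty+\gamma_<$ within $c+1$ of $W_j$ matter. For these, (c) with $x=\gamma_\vee$ and suitable $\sC_0,\rho$ shows that $\gamma\in Y_j$ if and only if $s(H-\gamma_<)$ is the inner side for each facet hyperplane $H$ of $W_j$. Now (b) gives the first claim. In the second, any finitely many of the sides $s(C)$ contain a common generic point arbitrarily near to $\theta_\infty$. Such points serve as phases on arbitrarily large balls.
\end{proof}

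\subsection{Reading cuts from patches}
The next lemma is a version of the comparison of acceptance domains and cut regions in \cite[Section 4]{KW21}.

\begin{lemma}\label{lem: reading}
Given $\rho,\epsilon>0$, the following hold for large $R$. Suppose that $\theta,\theta'$ are generic and that $Y(\theta)$ and $Y(\theta')$ agree on $\{\gamma\mid\|\gamma_\vee-x\|\leq R\}$. Then $\|\theta-\theta'\|\leq\epsilon$. Moreover, if $H=\{\ell=b\}$ is the hyperplane of a large facet and $\|P_\ell(\gamma-x+\theta)\|\leq\rho$, then $H-\gamma_<$ does not separate $\theta$ from $\theta'$.
\end{lemma}

\begin{proof}
By minimality, for large $R$ the points $\theta+\gamma_<$ with $\gamma\in Y_1(\theta)$ and $\|\gamma_\vee-x\|\leq R$ are $\epsilon$-dense in $W_1$, whatever $\theta$ and $x$ are. They remain in $W_1$ when translated by $\theta'-\theta$. Taking one which is nearly extreme in that direction gives $\|\theta-\theta'\|\leq\epsilon$.

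Suppose that $H-\gamma_<$ separates the two points. Then $\ell(\gamma+\theta)$ is close to $b$, so $L_\ell(\gamma-x+\theta)$ is bounded in terms of $\rho$. Changing $\gamma$ by an element of $\Gamma^H$, we may assume that $\gamma-x+\theta$ is bounded in terms of $\rho$. The segment from $\theta+\gamma_<$ to $\theta'+\gamma_<$ then crosses $H$ in a fixed compact set. Finitely many $\Gamma^H_<$-translates of the relative interior of the facet cover this set. After a further bounded change of $\gamma$, the crossing point therefore lies in the facet, at distance at least some $\delta(\rho)>0$ from the other facet hyperplanes of its window. We may assume that $\epsilon<\delta(\rho)$. Exactly one end of the segment then lies in the window. Since $\gamma_\vee-x$ is bounded, this is a contradiction for large $R$.
\end{proof}

\subsection{Proof of Proposition \ref{prop: forcing}}
We first define the sides $s(C)$. Next we show that the phase is bounded, and then that the sides are given by thresholds. Finally we show that the thresholds form a periodic redrawing.

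In each orbit in $\sC$ fix the hyperplane $H$ of a large facet, and a form for it. By (2) these forms span the dual of $\intl$. Choose $\Gamma_0\leqslant\Gamma$ of finite index such that $\ell_i(\Gamma_0)\subseteq S$ for each additive concurrence in $\sK$, with $S$ as in \eqref{eq: slide}. Below, $\epsilon$ denotes a quantity which tends to $0$ as $R\to\infty$, uniformly in $Y$.

\subsubsection*{Step 1: sides}
By Lemma \ref{lem: reading}, $\|\theta(x)-\theta(y)\|\leq\epsilon$ when $\|x-y\|\leq R/2$. A fixed periodic partition of unity on $\phy$ therefore gives an $O(\epsilon)$-Lipschitz map $\tilde\theta$ with $\|\tilde\theta-\theta\|\leq\epsilon$. Put $\sigma(x)=x-\tilde\theta(x)$.

Let $Q\colon\tot\to U$ be a fixed linear map with $Q(\phy)=U$, and let $J\colon U\to\phy$ be a right inverse. For small $\epsilon$, the map $\Psi(x)=x-JQ\tilde\theta(x)$ is a $2$-bi-Lipschitz homeomorphism of $\phy$, and
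\begin{equation}\label{eq: straighten}
Q\sigma=Q\Psi .
\end{equation}
So $Q\sigma$ is onto, and the preimages of convex sets are path connected. By (1), this applies to each $P_\ell$. It also applies to $(P_{\ell_1},\dots,P_{\ell_{q-1}})$ for each additive circuit occurring in $\sK$.

Say that the cut $H-\gamma_<$, with form $\ell$, is {\bf $r$-visible} from $x$ if $\|P_\ell(\gamma-\sigma(x))\|\leq r$. Since $L_\ell(\Gamma_0)$ is a lattice, there is a constant $r_0$ with the following property:
\begin{itemize}
\item[($*$)] for each $x$, each $\Gamma_0$-orbit in $\sC$ and each open interval $I$ of length $r_0$, the orbit contains a cut $\{\ell=b\}$ with $b\in I$ which is $r_0$-visible from $x$.
\end{itemize}
Fix $r_1\geq r_0+1$, large in terms of $\sK$, $\sC_0$ and $\rho$ but independent of $R$. From now on `visible' means $r_1$-visible. The set of $x$ from which a given cut $C$ is visible is non-empty and path connected. By Lemma \ref{lem: reading}, for large $R$ the phases at two such points at distance at most $1$ lie on the same side of $C$. So all of these phases lie on one side, which we take as $s(C)$.

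Let $(C_i)$ be one of a finite set of representatives of the additive concurrences in $\sK$, and let $\gamma\in\Gamma$. By \eqref{eq: straighten} there is $x$ with $P_{\ell_i}\sigma(x)=P_{\ell_i}(\gamma)$ for $i<q$. This also holds for $i=q$, because $\sum P_{\ell_i}=0$. By Lemma \ref{lem: projections} these equations do not depend on how the forms are scaled. So all of the $C_i-\gamma_<$ are visible from $x$, and their sides contain $\theta(x)$. This proves (d).

\subsubsection*{Step 2: the phase is bounded}
If $\|P_\ell\sigma(x)-P_\ell\sigma(y)\|\leq1$ then $|\ell\theta(x)-\ell\theta(y)|\leq r_0$. Indeed, otherwise ($*$) would give a cut which is visible from both points and separates their phases. Hence
\[
\ell\tilde\theta(x)=f_\ell(P_\ell\sigma(x))+O(1)
\]
for a locally bounded function $f_\ell$. Sum this over an additive circuit. By \eqref{eq: straighten},
\[
f_{\ell_1}(p_1)+\dots+f_{\ell_q}(p_q)=O(1)\qquad\text{for all $p_i\in\widehat G_0$ with $\textstyle\sum p_i=0$.}
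\]
Setting all but three variables to zero shows that $f_\ell(p+p')-f_\ell(p)-f_\ell(p')$ is bounded. As in Hyers' theorem \cite{Hye41}, the limit $\varphi_\ell(p)=\lim2^{-j}f_\ell(2^jp)$ is additive and within a bounded distance of $f_\ell$. Being locally bounded, it is linear. By (1), for every form of $\sC$ we obtain
\begin{equation}\label{eq: linear}
\ell\tilde\theta(x)=\varphi_\ell P_\ell(x-\tilde\theta(x))+O(1).
\end{equation}

The left-hand side is $O(\epsilon)$-Lipschitz, so $\|\varphi_\ell\|\ll\epsilon$ by \eqref{eq: straighten}. The restrictions of the functionals $\ell+\varphi_\ell P_\ell$ to $\intl$ therefore still span its dual. Solving \eqref{eq: linear} gives $\tilde\theta(x)=Tx+O(1)$ for a linear map $T$, which satisfies $\ell Tx=\varphi_\ell P_\ell(x-Tx)$ for every $\ell$. For $z\in D_\ell$ we have $P_\ell z=0$, and so
\[
|\ell Tz|\ll\epsilon\|T\|\|z\| .
\]
By (2), the linear map $T\mapsto(\ell T|_{D_\ell})_\ell$ is injective. Hence $\|T\|\ll\epsilon\|T\|$. For large $R$ this forces $T=0$, so $\theta$ is bounded.

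\subsubsection*{Step 3: thresholds}
Take an additive concurrence $(\{\ell_i=b_i\})$ in $\sK$. Let $A_i$ be the set of $g\in S$ for which the chosen side of $\{\ell_i=b_i+g\}$ is $\{\ell_i<b_i+g\}$, and let $B_i=S\setminus A_i$. By Step 2, $A_i$ is bounded below and $B_i$ is bounded above. By \eqref{eq: slide} and (d), Lemma \ref{lem: threshold} applies.

Thus, for each $C\in\sC$ with form $\ell$, there is a number $\tau$ with the following property. The chosen side of a cut $\{\ell=b\}$ in the $\Gamma_0$-orbit of $C$ is $\{\ell<b\}$ if $b>\tau$, and is $\{\ell>b\}$ if $b<\tau$. The levels $b$ are dense, so $\tau$ is unique. Define $u(C)$ by $\ell(u(C))=\tau$. Then $u$ is $\Gamma_0$-invariant, and $u(C)$ lies in the closure of $s(C)$. By ($*$),
\begin{equation}\label{eq: uniform}
|\ell\theta(x)-\ell(u(C))|\leq r_0\qquad\text{for all }x.
\end{equation}
In particular the oscillation of $\theta$ is bounded independently of $r_1$, $R$ and $Y$.

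\subsubsection*{Step 4: the thresholds form a redrawing}
Let $C_i=\{\ell_i=b_i\}$ be a concurrence in $\sK$, taken from a finite set of representatives modulo $\Gamma_0$. Suppose that $\sum\ell_i(u(C_i))\neq0$. Changing all signs if necessary, we may assume that the sum is negative. The map $(\ell_i)$ sends $\intl$ onto the vectors with sum zero, and $(\Gamma_0)_<$ is dense. So there is $\gamma\in\Gamma_0$ with
\[
\ell_i(u(C_i))<b_i-\ell_i(\gamma)\qquad\text{for all }i.
\]
By \eqref{eq: uniform} we can choose it so that $\gamma_<+\theta(x)$ is bounded for all $x$, independently of $r_1$, $R$ and $Y$. Every $C_i-\gamma_<$ is then visible from $x=\gamma_\vee$. Hence $\ell_i\theta(x)<b_i-\ell_i(\gamma)$ for all $i$, and summing gives $0<0$.

So $u$ is a periodic $\sK$-redrawing. By (3), one point $\theta_\infty$ represents every $u(C)$. This gives (b), and \eqref{eq: uniform} gives (a). By (a), the cuts in (c) are visible from $x$ if $r_1$ is large enough, which gives (c). \qed

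\section{Local rules at minimal complexity}\label{sec: minimal}

\begin{theorem}\label{thm: minimal}
Let $\Lambda$ be an aperiodic polytopal cut and project set with $p(r)\ll r^d$. The following are equivalent.
\begin{enumerate}
\item $\Lambda$ has perfect local rules.
\item $\Lambda$ has strong local rules.
\item The arrangement of cuts is rigid.
\end{enumerate}
\end{theorem}

\subsection{Rigidity is sufficient}
The splitting of the lattice in the next proof is part of the structure theory of \cite{KW22}. We include the short argument.

\begin{lemma}\label{lem: structure}
Under the hypotheses of Theorem \ref{thm: minimal}, every facet is large and every circuit made of forms of facets is additive. There are finitely many orbits of concurrences.
\end{lemma}

\begin{proof}
Let $\ell_1,\dots,\ell_n$ be the forms of a flag. By aperiodicity their stabilisers have trivial intersection, so the rational map $L=(L_{\ell_i})\colon\tot\to\bigoplus\widehat{G_{\ell_i}}$ is injective. Theorem \ref{thm: KW} gives $\sum\dim L_{\ell_i}(\phy)\leq d$, and therefore $L(\phy)=\bigoplus L_{\ell_i}(\phy)$. No proper rational subspace of $\widehat{G_{\ell_i}}$ contains $L_{\ell_i}(\phy)$, so $L$ is onto. Comparing codimensions shows that $L_{\ell_i}(\phy)=\ker t$ for each $i$.

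In the coordinates $\ell_i$, the group $\Gamma_<$ thus has finite index in $\prod\ell_i(\Gamma)$, and each factor is dense in $\R$. Every facet hyperplane $H$ belongs to a flag, so $\Gamma_<^H$ is dense in $V(H)$ and the facet is large.

Any $q-1$ forms of a circuit extend to a flag. So their values on the $\Q$-span of $\Gamma$ can be prescribed independently, and the relation $\sum\ell_i=0$ gives $G_{\ell_i}\subseteq G_{\ell_j}$ for all $i\neq j$. The circuit is therefore additive. Its image of $\Gamma$ has finite index in $\{g\in\prod\ell_i(\Gamma)\mid\sum g_i=0\}$, which gives the last claim.
\end{proof}

\begin{proof}[Proof that $(3)\Rightarrow(1)\Rightarrow(2)$]
Let $\sC$ and $\sK$ consist of all cuts and all concurrences. Suppose that some cut lay in no concurrence. Its $2\Gamma$-orbit is a proper part of its $\Gamma$-orbit, and moving only that part would be a periodic redrawing which is not a translation. So every cut lies in a concurrence, and Proposition \ref{prop: forcing} applies by Lemma \ref{lem: structure}. The cuts through $\theta_\infty$ have distinct directions. By Lemma \ref{lem: Motzkin} and (d), their sides have a common point. Corollary \ref{cor: forcing} and Lemma \ref{lem: lift} now give both implications.
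\end{proof}

\subsection{Perturbations}
Consider any scheme and finite family of windows, and let $\Gamma_0\leqslant\Gamma$ have finite index. A {\bf perturbation} consists of a linear map $\tilde\pi\colon\tot\to\intl$ near $\pi_<$ and, for each facet hyperplane $H$ of each window, hyperplanes $\tilde H^\gamma$ near $H$ which depend only on $\gamma$ modulo $\Gamma_0$. These bound polytopes $\tilde W^\gamma_j$. Choose $\theta$ on none of the hyperplanes $\tilde H^\gamma-\tilde\pi\gamma$ and put
\[
\tilde Y_j=\{\gamma\in\Gamma\mid\theta+\tilde\pi\gamma\in\tilde W_j^\gamma\}.
\]
A {\bf sign vector} of a finite list of cooriented hyperplanes records the sides containing some point which lies on none of them.

\begin{lemma}\label{lem: perturbation}
For each $R$ there is a finite set $\Phi\subseteq\Gamma$ with the following property. Suppose that the perturbation is small enough, and that every sign vector of the hyperplanes $\tilde H^\gamma-\tilde\pi\gamma$, $\gamma\in\Phi$, is a sign vector of the corresponding hyperplanes $H-\gamma_<$. Then $\tilde Y$ is $R$-admissible.
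\end{lemma}

\begin{proof}
The lattices $(\pi_\vee,\tilde\pi)(\Gamma_0)$ have uniformly bounded covering radius. So there is $c_1$ such that, for each $x$, some $\gamma_0\in\Gamma_0$ has $\|(\gamma_0)_\vee-x\|\leq c_1$ and $\|\theta+\tilde\pi\gamma_0\|\leq c_1$. Let $\theta_1$ be a generic point whose unperturbed sign vector is the perturbed sign vector of $\theta+\tilde\pi\gamma_0$.

Include in $\Phi$ finitely many $\gamma$ for which the sets $\mathring W_1-\gamma_<$ cover the closed $c_1$-ball. This covering survives small perturbations, so $\|\theta_1\|$ is bounded by a constant. Include also all $\gamma$ with $\|\gamma_\vee\|\leq R+c_1$ and $\|\gamma_<\|\leq c_2$, for a large constant $c_2$. Then all points of $\tilde Y$ and of $Y(\theta_1-(\gamma_0)_<)$ over the $R$-ball at $x$ lie in $\gamma_0+\Phi$, where the two families agree.
\end{proof}

\subsection{Rigidity is necessary}

\begin{proof}[Proof that $(2)\Rightarrow(3)$]
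Let $u$ be a redrawing. Suppose that there are a linear map $A\colon\tot\to\intl$ and a finite index subgroup $\Gamma_0$ such that
\begin{equation}\label{eq: equivariant}
u(C+\gamma_<)=u(C)+A\gamma\qquad\text{for all }\gamma\in\Gamma_0 .
\end{equation}
Consider the perturbation
\[
\tilde\pi=\pi_<+\epsilon A,\qquad\tilde H^\gamma=H+\epsilon\big(u(H-\gamma_<)+A\gamma\big).
\]
It replaces each cut $C$ by $C+\epsilon u(C)$. A choice of sides which is impossible for the original cuts has a witness as in Lemma \ref{lem: Motzkin}. If $\sum b_i<0$, the witness persists for small $\epsilon$. If $\sum b_i=0$, it consists of the two sides of one cut or comes from a concurrence, so again it persists. By Lemma \ref{lem: perturbation} and (2), for small $\epsilon>0$ the set $\tilde Y$ is exact at some $\theta'$.

First let $u$ be periodic, so that we may take $A=0$. Each coset of $\Gamma_0$ projects densely to $\intl$. Exactness therefore gives $\tilde W^\gamma-\theta=W-\theta'$ for every $\gamma$. Comparing facets shows that $\theta-\theta'$ represents every $\epsilon u(C)$, so $u$ is a translation.

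In general, $\tilde\pi$ is bounded on $\tilde Y$. By exactness, every point of $\phy$ is within a bounded distance of $\tilde Y$, so $A$ vanishes on $\phy$. It remains to show that each strain $T$ is the restriction of such a map $A$.

Choose one form $\ell$ for each direction of cuts, scaled so that the spaces $G_\ell$ are equal whenever they are proportional. By Lemma \ref{lem: structure}, every minimal relation $\sum c_i\ell_i=0$ involves a single space $G$, and we may assume that all $c_i\in F_G$. For each $G$ choose an $F_G$-linear projection $\Pi_G\colon\R\to G$. Since $\ell T$ vanishes on $D_\ell$, we have $\ell T=\psi_\ell L_\ell$ on $\phy$ for a linear functional $\psi_\ell$ on $\ker t$. For $C=\{\ell=b\}$ and $G=G_\ell$, define $u(C)$ by
\[
\ell(u(C))=\psi_\ell P_G(\Pi_Gb\otimes1).
\]

Suppose that $\sum c_ib_i=0$. By Lemma \ref{lem: projections}, the vectors $y_i=P_G(\Pi_Gb_i\otimes1)\in\widehat G_0$ satisfy $\sum(c_i\otimes1)y_i=0$. By additivity there is $x\in\phy$ with $y_i=L_{\ell_i}x$ for all $i$. Thus
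\[
\sum c_i\psi_{\ell_i}(y_i)=\sum c_i\ell_i(Tx)=0,
\]
and $u$ is a redrawing. The same calculation with $b_i=\ell_i(\gamma)$ shows that the functionals $\psi_\ell P_\ell$ satisfy every linear relation that the forms $\ell$ do. So $\psi_\ell P_\ell=\ell A$ for one linear map $A$. It satisfies \eqref{eq: equivariant} and restricts to $T$. Hence $T=0$.
\end{proof}

\begin{remark}\label{rem: finite}
Rigidity is a finite condition here. It fails if some cut lies in no concurrence. Otherwise, let $u$ be a periodic redrawing and consider a concurrence. By \eqref{eq: slide}, the bounded functions $h_i(g)=\ell_i(u(\{\ell_i=b_i+g\}))$ on $S$ satisfy $\sum h_i(g_i)=0$ whenever $\sum g_i=0$. So $h_i-h_i(0)$ is additive and bounded, and $h_i$ is constant. Every periodic redrawing is therefore invariant under the fixed subgroup $\Gamma_0$ of Section \ref{sec: forcing}. Modulo $\Gamma_0$ there are finitely many cuts and concurrences.
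\end{remark}

\begin{example}
Let $\Gamma=\Z[\zeta]$, embedded in $\mathbb C^2$ by the identity and a Galois conjugation. Suppose that the edges of the window lie on lines through points of $\Gamma_<$, and that their directions are precisely those of the powers of $\zeta$.

For $\zeta=e^{2\pi i/8}$, with conjugate $\zeta^3$, the direction $\R\zeta^{3j}$ has worm space $\R\zeta^j$. Complex conjugation is a strain. This recovers the absence of strong rules for the undecorated Ammann--Beenker pattern; compare \cite{Bur88}.

For $\zeta=e^{2\pi i/5}$, with conjugate $\zeta^2$, a strain $z\mapsto az+b\bar z$ must make $a\zeta^{-j}+b\zeta^{-3j}$ real for all $j$. This forces $a=b=0$. Any two non-parallel cuts meet in a point of $\Gamma_<$, through which all five directions pass. As in Remark \ref{rem: finite}, a periodic redrawing is constant on each direction, and the concurrences at $0$ make it a translation. So every such window gives perfect local rules.
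\end{example}

\section{Local rules with decorations}\label{sec: decorations}

We now drop all assumptions on the complexity, and that of aperiodicity.

\begin{theorem}\label{thm: decorated}
A polytopal cut and project set $\Lambda$ has a polytopal decoration with strong local rules if and only if
\begin{enumerate}
\item $\Lambda$ is algebraic, and
\item $\rk(H)>\beta_H$ for every facet hyperplane $H$ of the window.
\end{enumerate}
\end{theorem}

\begin{corollary}
If $d=2$, such a decoration exists if and only if $\Lambda$ is algebraic and $p(r)\asymp r^{k-2}$. If $k-d\geq2$ and $p(r)\ll r^d$, it exists if and only if $\Lambda$ is algebraic.
\end{corollary}

\begin{proof}
Each summand in Theorem \ref{thm: KW} lies between $1$ and $d$, and every $H$ belongs to a flag. Condition (2) says that no summand equals $d$.
\end{proof}

\subsection{The conditions are necessary}
Fix a decoration with strong local rules of radius $R$. The underlying point set of an $R$-legal set is then a translate of the projection of a subset of $\Gamma$ which is exact for $W$.

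\begin{proof}[Proof of (1)]
Apply Lemma \ref{lem: perturbation} to the cells, with $\Gamma_0=\Gamma'$. Take as unknowns the coordinates of $\tilde\pi$ on a basis of $\Gamma'$, and the coefficients of the inequalities defining the perturbed cells and a perturbation $\tilde W$ of $W$. Impose the following conditions.
\begin{itemize}
\item The map $\tilde\pi$ is the identity on $\Z^m$.
\item Every sign vector over $\Phi$ belongs to the finite list of unperturbed ones.
\item The perturbed cells lie in $\tilde W\times\R^m$, and their translates by a fixed large finite subset of $\Z^m$ cover $\tilde W\times[0,1]^m$.
\end{itemize}
These are first-order conditions with rational coefficients, and the original data satisfy them. By the Tarski--Seidenberg transfer principle \cite[Chapter 5]{BCR98}, they have real algebraic solutions arbitrarily near to the original data.

Such a solution gives an $R$-legal set. Its underlying subset of $\Gamma$ is $\{\gamma\mid\theta+\bar\pi\gamma\in\tilde W\}$ for some $\theta$, where $\bar\pi\colon\tot\to\intl$ is induced by $\tilde\pi$. This set is exact for $W$ at some $\theta_1$. As $\bar\pi$ is bounded on it, $\bar\pi$ vanishes on $\phy$. So $\bar\pi=B\pi_<$ with $B$ invertible, and density gives $B(W-\theta_1)=\tilde W-\theta$. Both $B\Gamma_<$ and the vertices of $\tilde W$ are algebraic, as required.
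\end{proof}

\begin{proof}[Proof of (2)]
Suppose that $D_H=0$. Then each coset of $\Gamma^H$ has only finitely many elements projecting into any bounded subset of $\intl$. Choose $\theta'\in\intl'$ above the relative interior of the facet in $H$, and on no cut other than $H\times\R^m$. Approaching $\theta'$ through generic points from the two sides gives two limiting coloured sets $X^+$ and $X^-$. They can differ at $\gamma$ only if the corresponding internal point lies on a facet of a cell parallel to $H\times\R^m$. Such $\gamma$ lie in finitely many cosets of $\Gamma^H$ and have bounded $\gamma_<$. So $X^+$ and $X^-$ differ at finitely many points. Exactly one of them contains $0$.

Take a generic $\theta''$ whose coloured set agrees with $X^+$ on a very large ball, and replace $X^+$ by $X^-$ there. The result is $R$-legal. Its underlying subset of $\Gamma$ differs in a finite non-empty set from $Y(\theta)$, where $\theta\in\intl$ is the generic point below $\theta''$. If it were exact at $\theta_1$, comparing accumulation points in $\intl$ would give $W-\theta_1=W-\theta$, so $\theta_1=\theta$. But $Y(\theta)$ is the only set which is exact at $\theta$.
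\end{proof}

\subsection{Sturmian cuts}
Consider any scheme, and identify $\phy$ with $\R^d$. Restriction to $\phy$ embeds the dual lattice of $\Gamma$ as a subgroup $M\subseteq\R^d$. We write $\langle v,y\rangle$ for the pairing of $v\in\Q M$ with $y\in\tot$. It is $\Q$-linear in $v$, and equals $v\cdot y$ when $y\in\phy$.

Let $\lambda$ be a real algebraic number of degree $N\geq2$, with monic minimal polynomial $f(X)=\sum f_iX^i$, and let $K=\Q(\lambda)$. When $v,\lambda v\in\Q M$, put
\[
e_v(y)=\lambda\langle v,y\rangle-\langle\lambda v,y\rangle .
\]
This is $\Q$-linear in $v$. For $v\neq0$ it is a form with worm space $v^\perp$, and its stabiliser has rank $k-2$. It follows that the projected stabiliser spans $\ker e_v\cap\intl$. Hence a facet in this direction is large as soon as it contains a big enough ball.

A finite set $\sV\subseteq M$ with $\lambda\sV\subseteq M$ is {\bf linked} if it is a union of triples $\{v,w,v+w\}$, with $v$ and $w$ independent in $\R^d$, any two of which are joined by a chain of overlapping triples. Its {\bf Sturmian cuts} are the hyperplanes
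\[
\sC=\big\{\{e_v=g\}\mid v\in\sV,\ g\in\Z+\lambda\Z\big\}.
\]
They form finitely many orbits, since $e_v(\Gamma)$ has finite index in $\Z+\lambda\Z$. Let $\sK$ consist of all concurrences with circuit $(e_v,e_w,-e_{v+w})$ for one of the triples, together with the orbits of all concurrences through the origin.

\begin{lemma}\label{lem: Sturmian}
Suppose that $\sV$ is linked, that the forms $e_v$ with $v\in\sV$ span the dual of $\intl$, and that $\Q\sV$ contains a line $K\xi\neq0$. Then $\sK$ has finitely many orbits, the circuits of the triples are additive, and hypotheses (1)--(3) of Proposition \ref{prop: forcing} hold.
\end{lemma}

\begin{proof}
We have $L_{e_v}(y)=\lambda\otimes\langle v,y\rangle-1\otimes\langle\lambda v,y\rangle$. In a triple, $v,\lambda v,w,\lambda w$ are independent over $\Q$ and $v,w$ are independent over $\R$. So its circuit is additive and has finitely many orbits of concurrences. This gives (1).

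Let $T$ be a strain. Since $e_vT$ vanishes on $v^\perp$, we have $e_v(Tx)=\tau_v\,v\cdot x$ for some $\tau_v\in\R$. In a triple, $\tau_vv+\tau_ww=\tau_{v+w}(v+w)$, so the three numbers agree. Thus $e_v(Tx)=\tau\,v\cdot x$ for one number $\tau$ and all $v\in\Q\sV$. By induction on $i$,
\[
\langle\lambda^i\xi,Tx\rangle=\lambda^i\langle\xi,Tx\rangle-i\lambda^{i-1}\tau\,\xi\cdot x .
\]
Multiplying by $f_i$ and summing gives $f'(\lambda)\tau\,\xi\cdot x=0$ for all $x$. Hence $\tau=0$ and $T=0$, which is (2).

Let $u$ be a periodic $\sK$-redrawing. The bounded functions $h_v(g)=e_v(u(\{e_v=g\}))$ satisfy $h_v(g)+h_w(g')=h_{v+w}(g+g')$, so they are constant. By the concurrences through the origin, these constants satisfy every linear relation that the $e_v$ do. So $h_v=e_v(\theta)$ for one $\theta$, which is (3).
\end{proof}

We record two identities. If $K\xi\subseteq\Q M$, a telescoping sum gives
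\begin{equation}\label{eq: telescope}
\lambda^i\langle\xi,y\rangle-\langle\lambda^i\xi,y\rangle=\sum_{j<i}\lambda^je_{\lambda^{i-1-j}\xi}(y).
\end{equation}
Put $r_j=\sum_{i>j}f_i\lambda^{i-1-j}$ for $0\leq j<N$. These numbers are a $\Q$-basis of $K$, since $r_j$ is monic of degree $N-1-j$ in $\lambda$. Multiplying \eqref{eq: telescope} by $f_i$ and summing gives
\begin{equation}\label{eq: relation}
\sum_{j<N}\lambda^je_{r_j\xi}=\sum_{j<N}r_je_{\lambda^j\xi}=0 .
\end{equation}

\subsection{The conditions are sufficient}
Assume (1) and (2) of Theorem \ref{thm: decorated}. Since $0<\dim D_H<d$, we have $d\geq2$. The plan is as follows.
\begin{enumerate}
\item Enlarge the scheme so that it has plenty of Sturmian cuts.
\item Express the form of each facet of $W$ through Sturmian forms which vary along a worm.
\item Add a window which carries the side of that facet along the worm, to a place where the Sturmian cuts decide it.
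\item Record all of the windows in a colouring of $\Lambda$.
\end{enumerate}

\subsubsection*{Step 1: the enlarged scheme}
Take $\Gamma=\Z^k$. Choose coordinates on $\intl$, and translate $W$, so that the matrix of $\pi_<$ and the vertices of $W$ have entries in a real number field $K=\Q(\lambda)$, with $\lambda>0$. By density its degree $N$ is at least $2$. Identify $\phy$ with $\R^d$ using a basis in $K^k$, so that $M\subseteq K^d$.

Extend a $\Z$-basis of $M$ to a $\Q$-basis of $K^d$, and let $M'$ be its $\Z$-span. Put $\tot'=\mathrm{Hom}_\Q(K^d,\R)$ and $\Gamma'=\mathrm{Hom}(M',\Z)$. Embed $\phy$ in $\tot'$ as the space of $K$-linear maps $v\mapsto v\cdot x$. Restriction $\tot'\to\tot$ is the identity on $\phy$ and maps $\Gamma'$ onto $\Gamma$. Let $\intl'$ be the preimage of $\intl$. No non-zero element of $M'$ vanishes on $\phy$, so $\Gamma'_<$ is dense. After a linear identification $\intl'=\intl\times\R^m$, this is a scheme of the kind required for a decoration.

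We work in this scheme from now on. The functional $e_v$ is defined for every $v\in K^d$. The common zeros of these functionals are the $K$-linear maps, so they span the dual of $\intl'$.

\subsubsection*{Step 2: the facets}
Let $\ell\leq b$ be the inequality of a facet hyperplane $H$ of $W$, with coefficients in $K$, pulled back to $\tot'$. Write
\[
\ell=\sum_{i<N}\lambda^i\langle\xi_i,\cdot\rangle,\qquad b=\sum_{j<N}\lambda^jb_j,\qquad\text{with }\xi_i\in\Q M,\ b_j\in\Q .
\]
The stabiliser $\Gamma^H$ is the common kernel of the $\xi_i$ in $\Gamma$. Since $D_H\neq0$, there is a non-zero $z\in K^d\subseteq\phy$ with $\xi_i\cdot z=0$ for all $i$. Let $z^\perp=\{v\in K^d\mid v\cdot z=0\}$, and choose $\zeta$ with $K^d=z^\perp\oplus K\zeta$.

As $\ell$ vanishes on $\phy$, we have $\sum\lambda^i\xi_i=0$ in $K^d$. So \eqref{eq: telescope} gives $\ell=\sum\lambda^je_{w_j}$ with $w_j\in z^\perp$. Adding \eqref{eq: relation} for $\zeta$, we obtain
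\begin{equation}\label{eq: facet}
\ell-b=\sum_{j<N}\lambda^j(e_{v_j}-b_j),\qquad v_j=w_j+r_j\zeta\neq0 .
\end{equation}

Let $\tot_z\subseteq\tot'$ be the annihilator of $z^\perp$, and let $\Gamma_z=\Gamma'\cap\tot_z$. Then $\tot_z$ is a rational subspace of dimension $N$, it meets $\phy$ in $\R z$, and $\ell$ vanishes on it. Every $v\in K^d$ which annihilates $z$ annihilates $\tot_z$. Hence $(\Gamma_z)_<$ is dense in $(\tot_z)_<\cong\tot_z/\R z$. On $\tot_z$ we have $e_{v_j}=e_{r_j\zeta}$, and the common zeros of these forms there are $\R z$. It follows that
\begin{equation}\label{eq: dense}
\{(e_{v_j}(\delta))_j\mid\delta\in\Gamma_z\}\ \text{ is dense in }\ \Big\{y\in\R^N\ \Big|\ \sum\lambda^jy_j=0\Big\},
\end{equation}
and that a bound on $(e_{v_j}(\delta))_j$ bounds the distance from $\delta$ to $\R z$.

For each facet, take the vectors $v_j$, a $\Q$-basis $\mathscr B_1$ of $z^\perp$ and a $\Q$-basis $\mathscr B_2$ of $K\zeta$. Choose $w\in K^d$ parallel to none of these vectors $v$, and let $\sV$ consist of $w$, all $v$ and all $v+w$. Multiply these vectors, and the inequalities $\ell\leq b$, by a suitable positive integer. We may then assume that $\sV\cup\lambda\sV\subseteq M'$ and that every $b_j$ is an integer. Now $\sV$ is linked and spans $K^d$ over $\Q$, so Lemma \ref{lem: Sturmian} applies. Call a polytope {\bf Sturmian} if its facets lie in cuts of $\sC$.

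\subsubsection*{Step 3: the windows}
We use windows of three kinds.

First, take finitely many Sturmian polytopes which make every cut of $\sC$ readable. They are obtained by intersecting a very big Sturmian polytope with a half-space bounded by one cut from each orbit.

Second, take a Sturmian polytope $Q$ with $Q+\Z^m\supseteq W\times\R^m$, and order $\Z^m$ lexicographically. The closure of $Q\setminus\bigcup_{a>0}(Q+a)$ can be divided into finitely many Sturmian polytopes $Q_i$ whose $\Z^m$-translates tile $Q+\Z^m$. We use the $Q_i$, and those of the sets $W'_i=Q_i\cap(W\times\R^m)$ which have interior. The translates of the $W_i'$ tile $W\times\R^m$.

Third, for each facet of $W$ and a large integer $\kappa$, put
\[
U_H^\circ=\{\ell\leq b\}\cap\{|e_v|\leq\kappa\text{ for }v\in\mathscr B_1\},\qquad
U_H=U_H^\circ\cap\{|e_v|\leq\kappa\text{ for }v\in\mathscr B_2\}.
\]
The set $U_H^\circ$ is invariant under $(\tot_z)_<$, and $U_H$ is a polytope, which we use as a window. We take $\kappa$ so large that $W'_i=Q_i\cap\bigcap_HU_H$ for all $i$.

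\begin{lemma}\label{lem: exact}
For large $R$, every $R$-admissible family $Y$ for these windows has all of its members exact at one point $\theta_\infty$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop: forcing}. Let $\sC_0$ contain the Sturmian hyperplanes used to define the windows, and the hyperplanes $\{e_{v_j}=b_j\}$. All bounds below are independent of $R$, $Y$ and $\gamma$, and we take $\rho$ larger than they are. By Corollary \ref{cor: forcing}, the sets belonging to the Sturmian windows are exact at $\theta_\infty$. By admissibility, the set belonging to $W_i'$ is the intersection of those belonging to $Q_i$ and the $U_H$. So it remains to treat the set $Y_H$ belonging to $U_H$.

Suppose that $\gamma\in Y_H$ or that $\theta_\infty+\gamma_<\in\mathring U_H$. In either case $\theta_\infty+\gamma_<$ is bounded. Put
\[
\Omega=\{\gamma'\in\gamma+\Gamma_z\mid|e_v(\theta_\infty+\gamma')|<\kappa\text{ for }v\in\mathscr B_2\}.
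\]
Adding a bounded vector of $\tot_z$ to $\theta_\infty+\gamma_<$ makes all of the forms $e_v$, $v\in\mathscr B_2$, vanish. The line $\R z$ acts minimally on $\tot_z/\Gamma_z$. So every point of the line $\gamma_\vee+\R z$ is within a bounded distance of $\Omega_\vee$.

Fix a large radius and consider the tube of that radius about this line. Let $x$ be in the tube, and let $\gamma'\in\Omega$ have $\gamma'_\vee$ at bounded distance from $x$. By (b) and (c) of the proposition, the inequalities defining $\Omega$ also hold with $\theta(x)$ in place of $\theta_\infty$. Hence $\gamma'\in Y_H$ if and only if
\begin{equation}\label{eq: carried}
\theta(x)+\gamma_<\in U_H^\circ .
\end{equation}
The same $\gamma'$ serves for any two points at distance at most $1$. Therefore \eqref{eq: carried} holds either throughout the tube or nowhere in it.

Suppose that $\gamma\in Y_H$. Then \eqref{eq: carried} holds at $\gamma_\vee$, and so throughout. The point $\theta_\infty+\gamma_<$ satisfies the Sturmian inequalities of $U_H$ by (b) and (c). Assume that $\ell(\theta_\infty+\gamma)>b$. By \eqref{eq: facet} and \eqref{eq: dense} there is $\gamma'\in\gamma+\Gamma_z$, at bounded distance from $\gamma+\R z$, with
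\[
e_{v_j}(\theta_\infty+\gamma')>b_j\qquad\text{for all }j.
\]
The point $x=\gamma'_\vee$ lies in the tube, and these inequalities pass to $\theta(x)$. By \eqref{eq: facet}, $\ell(\theta(x)+\gamma)=\ell(\theta(x)+\gamma')>b$, contradicting \eqref{eq: carried}. So $\theta_\infty+\gamma_<\in U_H$.

Conversely, suppose that $\theta_\infty+\gamma_<\in\mathring U_H$. In the same way, find $\gamma'\in\gamma+\Gamma_z$ with $e_{v_j}(\theta_\infty+\gamma')<b_j$ for all $j$. We also have $|e_v(\theta_\infty+\gamma')|<\kappa$ for $v\in\mathscr B_1$, because these forms vanish on $\Gamma_z$. All of these inequalities pass to the phase at $\gamma'_\vee$. So \eqref{eq: carried} holds there, and hence at $\gamma_\vee$. Since $\gamma\in\Omega$, we conclude that $\gamma\in Y_H$.
\end{proof}

\subsubsection*{Step 4: the colouring}
Choose $r$ so that every ball of radius $r/10$ meets $\Lambda$. For generic $\theta$, each point of the cut and project set has exactly one lift $\gamma\in\Gamma'$ with $\theta+\gamma_<\in\bigcup W_i'$. As its colour take
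\[
\{(\delta,j)\mid\delta\in\Gamma',\ \|\delta_\vee\|\leq r,\ \gamma+\delta\in Y_j(\theta)\},
\]
where $j$ runs over all windows of Step 3. Only finitely many $\delta$ with $\|\delta_\vee\|\leq r$ have $\delta_<$ in the difference of two windows. Cut the $W'_i$ along all facet hyperplanes of the windows, translated by the corresponding vectors $-\delta_<$. The colour is constant on the interior of each resulting cell, so this is a polytopal decoration.

Let $X$ be $R$-legal, with $R$ large, and translate it so that $0\in X$. For points of $X$ at distance at most $r$, the colours specify the difference of their lifts in $\Gamma'$. By legality, these differences sum to zero around every triangle with sides at most $r$. Since $X$ is $r/10$-dense in the simply connected space $\phy$, every closed path with such steps decomposes into such triangles. So there is a lift $y\mapsto\hat y\in\Gamma'$ of $X$ with the specified differences.

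Let $Y_j$ consist of all $\hat y+\delta$ with $(\delta,j)$ in the colour of $y$. On each $R$-ball, $X$ agrees with a translate of $\Lambda'$, and away from the boundary of the ball their lifts differ by a constant. Thus $Y$ is $R/2$-admissible, and $X$ is recovered from $Y$ by the colouring rule. By Lemma \ref{lem: exact}, every $Y_j$ is exact at $\theta_\infty$.

Let $\gamma\in\Gamma$ be non-singular for $\theta_\infty$. If its internal point lies in no cell, then exactness for the $W'_i$ gives $\gamma_\vee\notin X$. Otherwise it has a lift $\gamma'$ with $\theta_\infty+\gamma'_<$ interior to a cell. None of the points $\theta_\infty+\gamma'_<+\delta_<$ with $\|\delta_\vee\|\leq r$ then lies on the boundary of a window. By exactness, $\gamma_\vee$ belongs to $X$ and has the colour of that cell. So the decoration has strong local rules, and Theorem \ref{thm: decorated} is proved. \qed

\section{Perfect local rules with high complexity}\label{sec: examples}

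The familiar cut and project sets with perfect local rules have minimal complexity. We finish by showing that this is not forced, even in the plane and with a convex window.

\begin{theorem}\label{thm: examples}
For every $N\geq3$ there is an aperiodic polytopal cut and project set with $d=2$ and $k=N+2$ which has perfect local rules without decoration and satisfies $p(r)\asymp r^N$. In particular it is not linearly repetitive.
\end{theorem}

\begin{proof}
Let $\lambda$ be a real algebraic unit of degree $N$. Put $M=\Z[\lambda]\times(\Z+\lambda\Z)\subseteq\R^2$, $\tot=\mathrm{Hom}(M,\R)$ and $\Gamma=\mathrm{Hom}(M,\Z)$. Embed $\phy=\R^2$ by the dot product, and choose a complement $\intl$ containing no non-zero lattice point. This scheme is aperiodic because $\lambda$ is irrational.

Let $a_i=(\lambda^i,0)$ for $0\leq i<N$, let $\eta=(0,1)$, and let $\sV$ be the union of the triples $\{a_i,\eta,a_i+\eta\}$. The $N+1$ forms $e_{a_i},e_\eta$ span the $N$-dimensional dual of $\intl$. So their only relation is $\sum r_ie_{a_i}=0$, given by \eqref{eq: relation}. Since $\lambda$ is a unit, each pair $v,\lambda v$ with $v\in\sV$ is part of a basis of $M$, and so $e_v(\Gamma)=\Z+\lambda\Z$.

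Let $W=\{|e_v|\leq b_v\text{ for }v\in\sV\}$, where $b_v$ is an integer nearest to $\kappa\|e_v\|$ and norms are taken on $\intl$. For large $\kappa$, each $v$ contributes large facets. Thus the cuts of $W$ are precisely the Sturmian cuts, and all are readable. Every worm space is a line, so Theorem \ref{thm: KW} gives $p(r)\asymp r^N$.

By Lemma \ref{lem: Sturmian}, Proposition \ref{prop: forcing} applies. Call $v\in\sV$ \emph{active} if $e_v(\theta_\infty)\in\Z+\lambda\Z$. If two members of a triple are active then so is the third. By Corollary \ref{cor: forcing} and Lemma \ref{lem: lift}, it remains to show that the sides of the cuts through $\theta_\infty$ have a common point.

Suppose first that every $a_i$ is active, with $e_{a_i}(\theta_\infty)=\lambda p_i-p_i'$ for integers $p_i,p_i'$. Choose $\gamma\in\Gamma$ with $\langle a_i,\gamma\rangle=-p_i$ for all $i$. The numbers $e_{a_i}(\theta_\infty+\gamma)$ are integers satisfying the relation with coefficients $r_i$, so they vanish. The value $e_\eta(\gamma)$ may be chosen freely in $\Z+\lambda\Z$. We arrange that $|e_\eta(\theta_\infty+\gamma)|\leq1$, and that it vanishes if $\eta$ is active. Then $\theta_\infty+\gamma_<$ is bounded, and every cut through $\theta_\infty$ has the form $\{e_v=0\}-\gamma_<$. By (c), all of their sides contain $\theta(\gamma_\vee)$.

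Otherwise, let $I$ be the proper subset of indices for which $a_i$ is active. Suppose that $\eta$ is active. The active vectors are then $\eta$ and the triples with $i\in I$. The forms $e_\eta$ and $e_{a_i}$, $i\in I$, are independent. By (d), the sides of each active triple meet in an open cone at $\theta_\infty$. Fix a value of $e_\eta$ on the required side, and choose the value of each $e_{a_i}$ separately. This gives a common point.

Finally, suppose that $\eta$ is not active. At most one of $a_i$ and $a_i+\eta$ is then active for each $i$. A relation among the active forms would have to involve every $i$, with coefficients proportional to the $r_i$. Its coefficient of $e_\eta$ would be proportional to $\sum_{i\notin I}r_i$, which is non-zero. So the active forms are independent, and any choice of sides has a common point.
\end{proof}

\end{document}
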